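\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\K{\mathbb K}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\cQ{\mathcal Q}
\def\cV{\mathcal V}
\def\eps{\varepsilon}
\def\dimH{\dim_{\rm H}}
\def\dimB{\overline{\dim}_{\rm B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jet}{jet}

\begin{document}

\title[Intersections of holomorphic Cantor sets]{Palis' conjecture and a sharp form of Furstenberg's intersection inequality for holomorphic Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
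We prove that for an open and dense set of pairs of holomorphic iterated function systems, the attractors $K,L\subset\C$ satisfy
$$\dimB\,(uK+v)\cap L\le\max\{0,h\},\qquad h=\dimH K+\dimH L-2,$$
for all complex $u\ne0$ and $v$. When $h>0$, every such intersection has finite $h$-dimensional Hausdorff measure, and this measure is positive for all $v$ in an open subset of $\C$ which is dense in $L-uK$. This gives Palis' conjecture and the Moreira--Yoccoz stable intersection theorem for holomorphic systems. The results follow from a more general one: under an explicit non-resonance condition, every non-degenerate holomorphic image of the product of the Hausdorff measures has a H\"older continuous density when $h>0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}

We study how two dynamically defined Cantor sets intersect. If the sets come from unrelated dynamical systems, their codimensions should add, and this should happen in every relative position rather than in almost every one. Furstenberg \cite{Fu} conjectured a precise statement of this kind. If $A,B\subset[0,1]$ are closed and invariant under $\times p$ and $\times q$ modulo $1$, and $\log p/\log q$ is irrational, then
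\begin{equation}\label{eq:F}
\dimH\,(uA+v)\cap B\le\max\{0,\dimH A+\dimH B-1\}\quad\text{for all }u,v\in\R.
\end{equation}
The conjecture was proved independently by Shmerkin \cite{Sh} and Wu \cite{Wu}, and Austin \cite{Au} gave a third proof. It has been extended to higher dimensions by Corso and Shmerkin \cite{CS}, and to non-homogeneous self-similar sets satisfying a Diophantine condition by Shmerkin and Usuki \cite{SU}. Wu \cite[Remark 1.5]{Wu} raised the problem of allowing non-linear attractors.

Inequality \eqref{eq:F} concerns only exponents, and it is one-sided. When its right-hand side is positive one expects equality for an open set of translations, but it is already difficult to find an open set of translations with non-empty intersection. This is the subject of a conjecture of Palis \cite{Pa}, which arose in the study of homoclinic bifurcations: for a generic pair of dynamically defined Cantor sets, the arithmetic difference either is null or has non-empty interior. Moreira and Yoccoz \cite{MY} proved it for smooth Cantor sets on the line. They showed that an open and dense set of pairs with dimension sum greater than one have translates which intersect stably.

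In the complex plane the threshold for the dimension sum is two. Stable intersections of very thick planar Cantor sets underlie Buzzard's construction \cite{Bu} of the Newhouse phenomenon in $\C^2$; see also Ara\'ujo and Moreira \cite{AM}. Biebler \cite{Bi} gave a thickness criterion for attractors of holomorphic iterated function systems, and Moreira and Zamudio \cite{MZ} computed the dimension of the difference set. At the sharp threshold, Ara\'ujo, Moreira and Zamudio \cite{AMZ} proved the analogue of the Moreira--Yoccoz theorem for smooth maps which are conformal at the points of the Cantor set. Their perturbations, like those of \cite{MY}, move many small pieces independently, and they are taken in this larger smooth class. To our knowledge the problem for holomorphic maps has remained open.

There is a parallel question for measures. Algom, Rodriguez Hertz and Wang \cite{ARW} recently proved absolute continuity, at the sharp threshold, for convolutions of non-linear self-conformal measures on the line and for all projections of such measures in the plane. Jin and Sahlsten \cite{JS} have related results for self-similar measures. Absolute continuity gives difference sets of positive measure and describes almost every intersection. To obtain interior points, and to control every intersection, we shall prove that the density is continuous.

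Let $\D$ be the unit disc. Let $\mathcal A$ be the Banach space of holomorphic functions on $\D$ which are $C^1$ on $\overline\D$. A {\em holomorphic IFS} is a finite family $\Phi=(f_i)_{i\in I}\in\mathcal A^I$, with $\sharp I\ge2$, such that
\begin{itemize}
\item[(1)] each $f_i$ maps $\overline\D$ injectively into $\D$, and $0<|f_i'|<1$ on $\overline\D$;
\item[(2)] the sets $f_i(K)$ are pairwise disjoint, where $K=\bigcup_if_i(K)$ is the attractor.
\end{itemize}
These systems form an open subset of $\mathcal A^I$. Throughout, $\Psi=(g_j)_{j\in J}$ is a second holomorphic IFS, with attractor $L$. The alphabets $I$ and $J$ are arbitrary but fixed.

\begin{theorem}\label{thm:main}
For an open and dense set of pairs $(\Phi,\Psi)$, the following holds for every $u\in\C\setminus\{0\}$. Put $h=\dimH K+\dimH L-2$.
\begin{itemize}
\item[(1)] For every $v\in\C$ we have $\dimB\,(uK+v)\cap L\le\max\{0,h\}$.
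\item[(2)] If $h>0$, then $v\mapsto\mathcal H^h\big((uK+v)\cap L\big)$ is bounded on $\C$, and it is positive on an open subset of $\C$ which is dense in $L-uK$. In particular, $L-uK$ is the closure of its interior.
\end{itemize}
\end{theorem}

We say that $K+v$ and $L$ {\em intersect stably} if $(\tilde K+\tilde v)\cap\tilde L\neq\emptyset$ for all $(\tilde\Phi,\tilde\Psi,\tilde v)$ close to $(\Phi,\Psi,v)$.

\begin{theorem}\label{thm:stable}
Among the pairs of holomorphic IFSs with $\dimH K+\dimH L>2$, there is an open and dense set for which $K+v$ and $L$ intersect stably for a dense set of $v\in L-K$.
\end{theorem}

If the dimension sum is less than two, then $L-K$ has zero area, so the threshold is sharp.

\subsection{Statements of general results}

The open and dense set in Theorem \ref{thm:main} is described in terms of Sullivan's limit geometries \cite{Su}. We think of $\omega=(\omega_1,\omega_2,\ldots)\in I^\N$ as a past, with $\omega_1$ its most recent letter. Its {\em limit geometry} is the univalent function on $\D$ given by
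$$h_\omega=h^\Phi_\omega=\lim_{n\to\infty}\frac{F_n-F_n(0)}{F_n'(0)},\qquad F_n=f_{\omega_n}\circ\cdots\circ f_{\omega_1}.$$
Let $\Lambda^{-1}$ be the smallest value taken on $\overline\D$ by the functions $|f_i'|$ and $|g_j'|$.

\begin{definition}\label{def:nr}
A {\em limit curve of $\Phi$ with past $\omega$} is a germ, at a point of $K$, of the preimage under $h_\omega$ of a real line. We call $\Phi$ {\em non-resonant} if no limit curve has two pasts $\omega,\tilde\omega$ with $\omega_1\ne\tilde\omega_1$.

A {\em limit curve of $(\Phi,\Psi)$ with past $(\omega,\eta)$} is a germ, at a point of $K\times L$, of a complex curve
$$\{(x,y):h^\Psi_\eta(y)=a\,h^\Phi_\omega(x)+b\},\qquad a,b\in\C,$$
whose slope at that point satisfies $\Lambda^{-1}\le|dy/dx|\le\Lambda$. We call the pair {\em non-resonant} if $\Phi$ and $\Psi$ are non-resonant and no limit curve of the pair has two pasts with $(\omega_1,\eta_1)\ne(\tilde\omega_1,\tilde\eta_1)$.
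\end{definition}

\begin{proposition}\label{prop:generic}
The non-resonant pairs form an open and dense set.
\end{proposition}

Let $\mu_K$ and $\mu_L$ denote the normalized Hausdorff measures on $K$ and $L$, in their respective dimensions.

\begin{theorem}\label{thm:pair}
Let $(\Phi,\Psi)$ be non-resonant, and put $h=\dimH K+\dimH L-2$. Let $\pi$ be holomorphic near $K\times L$, with both partial derivatives non-zero on $K\times L$.
\begin{itemize}
\item[(1)] Every fibre $(K\times L)\cap\pi^{-1}(v)$ has upper box dimension at most $\max\{0,h\}$.
\item[(2)] If $h>0$, then $\pi(\mu_K\times\mu_L)$ has a H\"older continuous density $\varrho$. There is $C>0$ such that every fibre can be covered by $C\rho^{-h}$ balls of radius $\rho$ for all $0<\rho<1$, and
$$C^{-1}\varrho(v)\le\mathcal H^h\big((K\times L)\cap\pi^{-1}(v)\big)\le C\quad\text{for all }v\in\C.$$
\end{itemize}
\end{theorem}

The proof needs a sharp bound on the intersections of $K$ with real lines. This is supplied by the next result, which is a non-linear counterpart of \cite[Theorem 1.6]{Wu}.

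\begin{theorem}\label{thm:plane}
Let $\Phi$ be non-resonant, and let $\pi$ be a real $C^\infty$ function near $K$ whose gradient does not vanish on $K$. Then statements {\rm(1)} and {\rm(2)} of Theorem \ref{thm:pair} hold for the fibres $K\cap\pi^{-1}(v)$, $v\in\R$, and for the measure $\pi\mu_K$, with $h=\dimH K-1$.
\end{theorem}

\begin{remark}
(1) Some hypothesis is needed. If $K=L$ and $\pi(x,y)=y-x$, then the fibre over $0$ has dimension $\dimH K>\max\{0,h\}$. For self-similar sets on the line, arithmetic independence does not even imply absolute continuity \cite{NPS}.

(2) Affine systems are resonant in the sense of Definition \ref{def:nr}, so our theorems do not contain \eqref{eq:F}. Nor do they cover the Cantor sets attached to horseshoes in $\C^2$, whose defining maps need not be holomorphic.

(3) Definition \ref{def:nr} is close in spirit to the conditions on the non-linearity of long compositions which are used in \cite{BKT,Ka} to verify exponential separation.
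\end{remark}

\subsection{Strategy of the proof}

Theorems \ref{thm:pair} and \ref{thm:plane} are proved by one argument. Let $\gamma$ be the largest exponential rate at which a fibre can branch. We show that the Littlewood--Paley pieces of the image measure are smaller, by a power, than the bound given by $\gamma$. This forces $\gamma$ to take its expected value, and it then gives H\"older continuity.

Suppose that one piece, of frequency $2^T$, shows no such gain at a point $v$. We descend at random through the cylinders close to the fibre over $v$, choosing each according to its contribution. The descent has entropy about $\gamma T$. At most steps there are many choices, and their contributions have almost the same phase.

Now magnify the cylinder reached at an intermediate time. We see a curve, which is the magnified fibre, and a point on it, which encodes the future of the descent. The key step is to show that the point almost determines the curve. Two curves through the same point separate gradually. At the scale where their distance becomes a definite fraction of a wavelength, the phases cannot be aligned along both. By non-resonance, the curve in turn determines the recent past. Thus the future of the descent almost determines its past, and the descent has small entropy. This is the contradiction.

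In the complex case a phase detects only one real component of the displacement between two curves, and this component is constant along real curves. We must therefore show that the descent does not concentrate near real curves. Theorem \ref{thm:plane} gives exactly the bound required.

Several of the ideas have earlier sources. The random descent is a finite version of Furstenberg's CP-process \cite{Fu}, and bringing many slices through a common point is central to Wu's proof \cite{Wu}. A worst-case exponent is used in \cite{SU}, and Littlewood--Paley pieces of projections are used in \cite{ARW}. The alternative between cancellation and alignment of phases goes back to Dolgopyat \cite{Do}. Apart from standard facts on conformal repellers, no result of these papers is used.

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up a common framework for the two theorems and states the main estimate. Section \ref{sec:memory} shows that a magnified fibre determines the past. The descent is constructed in Section \ref{sec:descent}, and in Section \ref{sec:few} we show that its future almost determines the fibre. Theorems \ref{thm:pair} and \ref{thm:plane} are proved in Section \ref{sec:proofs}, and the remaining statements in Section \ref{sec:generic}.

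\subsection{Summary of notation}\

\medskip
\begin{tabular}{ll}
\hline
$X,\ \mu,\ s$ & $K$ or $K\times L$, its measure and its dimension.\\
$\K,\ k$ & The range of $\pi$ ($\R$ or $\C$) and its real dimension.\\
$\cQ_t,\ G_Q$ & Boxes of size $2^{-t}$, and the natural map from $X$ onto $Q$.\\
$\gamma,\ \lambda$ & Branching exponents of fibres and of real lines.\\
$\cV,\ \tau_q$ & A space of oscillating functions, and translation by $q$.\\
$\sigma,\ W$ & A $\cV$-valued measure and its weights (Section \ref{sec:descent}).\\
$Q_i,\ Z_i$ & The descent at time $i$, and its future.\\
\hline
\end{tabular}

\section{Notation and preliminaries}\label{sec:prelim}

Logarithms and Shannon entropy $H$ are in base $2$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$. The real inner product on $\R$ or $\C$ is denoted by $\xi\cdot q$.

\subsection{The two cases}
Until the end of Section \ref{sec:proofs} we are in one of the following situations.
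\begin{itemize}
\item[(R)] $\Phi$ is non-resonant, $X=K\subset\R^2$, $\mu=\mu_K$ and $\K=\R$. We are given a family $\Pi$ of real functions on a neighbourhood of $X$, bounded in $C^r$ for every $r$, whose gradients are bounded away from zero.
\item[(C)] $(\Phi,\Psi)$ is non-resonant, $X=K\times L\subset\C^2$, $\mu=\mu_K\times\mu_L$ and $\K=\C$. We are given a bounded family $\Pi$ of holomorphic functions on a neighbourhood of $X$, whose partial derivatives are bounded away from zero.
\end{itemize}
In both cases, points are written as $z=(x,y)\in\K^2$. We put $s=\dimH X$ and $k=\dim_\R\K$. All constants are uniform in $\pi\in\Pi$.

\subsection{Boxes and limit geometries}\label{ss:boxes}
For a word $a=a_1\cdots a_n$, put $f_a=f_{a_1}\circ\cdots\circ f_{a_n}$. A {\em box} is a set $Q=G_Q(X)$, where $G_Q=f_a$ in case (R) and $G_Q=f_a\times g_b$ in case (C). For an integer $t\ge0$, let $\cQ_t$ be the partition of $X$ into the boxes whose words are minimal subject to $\sup|f_a'|\le2^{-t}$ and, in case (C), $\sup|g_b'|\le2^{-t}$.

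The following are standard consequences of bounded distortion; see \cite{PU}. A box $Q\in\cQ_t$ has diameter $\asymp2^{-t}$ and measure $\asymp2^{-st}$, and it lies at distance $\gtrsim2^{-t}$ from the other boxes of $\cQ_t$. On a fixed convex neighbourhood of $X$, the maps $2^t(G_Q-G_Q(0))$ are uniformly bi-Lipschitz and are bounded in $C^r$ for every $r$. Finally,
\begin{equation}\label{eq:jac}
\mu(G_QE)=2^{-st}\int_E\Delta_Q\,d\mu\qquad(E\subset X),
\end{equation}
where the functions $\Delta_Q\asymp1$ are uniformly Lipschitz.

Fix $\theta<1$ larger than all the $|f_i'|$ and $|g_j'|$. By the chain rule, $\log h_\omega'$ is the sum of a series whose $n$-th term is $O(\theta^n)$ on compact subsets of $\D$. Hence $h_\omega$ depends holomorphically on $\Phi$. It depends in a Lipschitz way on $\omega$ for the metric $\theta^{\min\{n:\omega_n\ne\tilde\omega_n\}}$, uniformly over nearby systems.

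\subsection{Two exponents}
A box $Q\in\cQ_t$ is {\em near} $v\in\K$ if $\dist(v,\pi(Q))\le2^{-t}$. Let $\gamma$ be the infimum of the numbers $\gamma'$ such that every $Q\in\cQ_t$ contains $O(2^{\gamma'j})$ boxes of $\cQ_{t+j}$ near $v$, uniformly in $\pi,v,Q,t$ and $j\ge0$. For $\gamma'>\gamma$ we then have
\begin{equation}\label{eq:tube}
\mu\big(Q\cap\pi^{-1}B(v,2^{-t-j})\big)\lesssim_{\gamma'}2^{-s(t+j)+\gamma'j}.
\end{equation}
The pigeonhole principle shows that $\max\{0,s-k\}\le\gamma\le s$.

In case (R), put $\lambda=0$. In case (C), let $\lambda\ge0$ be any number with the following property:
\begin{equation}\label{eq:lines}
\parbox{0.82\textwidth}{for every $\lambda'>\lambda$, the points of $K\cap B(x,\rho)$ lying within $2^{-j}\rho$ of a real line can be covered by $O_{\lambda'}(2^{\lambda'j})$ balls of radius $2^{-j}\rho$.}
\end{equation}
The bound is required to be uniform in $x$, $\rho\le1$, $j$ and the line.

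For a polynomial $p\in\K[x]$ of degree at most $r$, and a given point $x_0\in\K$, put
$$[p]_\rho=\max_{1\le a\le r}|p^{(a)}(x_0)|\rho^a.$$
Then $|p(x)-p(x_0)|\le2[p]_\rho$ on $B(x_0,\rho)$. Let $X_1$ be the projection of $X$ to the first coordinate.

\begin{lemma}\label{lem:poly}
Fix $r\ge1$ and $\lambda_1>\lambda$. For every large $n$ there is $c_n>0$ such that, whenever $\rho\le1$, $[p]_\rho=1$, $\xi\in\K$ is a unit vector and $a\in\R$, the set
$$\{x\in X_1\cap B(x_0,\rho):|\xi\cdot p(x)-a|\le c_n\}$$
can be covered by $2^{\lambda_1n}$ balls of radius $2^{-n}\rho$.
\end{lemma}

\begin{proof}
We may assume that $p(x_0)=0$ and $|a|\le3$. After rescaling the ball, the functions $\xi\cdot p-a$ form a compact family. Hence, if $c_n$ is small, the set in question lies within $2^{-n}\rho$ of the zero set $Y$ of some member of this family. We denote that member by $\xi\cdot p-a$ again. In case (R), the set $Y$ has at most $r$ points, and we are done.

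In case (C), fix $\lambda<\lambda_0<\lambda_1$ and a large integer $b$. Consider nested square grids of sides $\rho_i=2^{-bi}\rho$. Let $N_i$ be the number of squares of side $\rho_i$ which contain a point of $K\cap B(x_0,\rho)$ within $2^{-n}\rho$ of $Y$.

Suppose that $b(i+1)\le n$, and that such a square is at distance at least $A\rho_i$ from the zeros of $p'$. On its $\rho_i$-neighbourhood we have $|p''/p'|\lesssim(A\rho_i)^{-1}$, so the part of $Y$ in this neighbourhood lies within $O(\rho_i/A)$ of a line. If $b$ and then $A$ are large, \eqref{eq:lines} shows that the square contributes at most $2^{\lambda_0b}$ to $N_{i+1}$. There are only $O(A^2)$ other squares. Thus $N_{i+1}\le2^{\lambda_0b}N_i+O_b(1)$, and $N_i=O_b(2^{\lambda_0bi})$. Taking $i=\lfloor n/b\rfloor$ proves the lemma.
\end{proof}

\subsection{A space of oscillating functions}
Let $\|\cdot\|$ be the norm of $L^2(\K,(1+|v|)^{-20}dv)$. Convolution with a Schwartz function is bounded for this norm, with a bound depending on finitely many seminorms. Let $\cV$ be the real Hilbert space of real-valued $F$ with $\|F\|<\infty$ whose Fourier transform is supported in $\{\frac12\le|\xi|\le2\}$. Write $\tau_qF(v)=F(v-q)$.

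All $F\in\cV$ are reproduced by convolution with one Schwartz function. Therefore, for $F\in\cV$ and $|q|,|q'|\le1$,
\begin{equation}\label{eq:bern}
|F(0)|\lesssim\|F\|,\qquad\|\tau_qF\|\asymp\|F\|,\qquad\|\tau_qF-\tau_{q'}F\|\lesssim|q-q'|\,\|F\|.
\end{equation}

\begin{lemma}\label{lem:trans}
For every $0<c<1$ there is $c'>0$ with the following property. Let $0<\beta\le\frac18$, and let $S\subset B(0,\beta)$ be a finite set such that $\max_{q\in S}|\xi\cdot q|\ge c\beta$ for every unit vector $\xi$. Then
$$\max_{q\in S}\dist(\tau_qF,\R F)\ge c'\beta\|F\|\qquad(F\in\cV).$$
\end{lemma}

\begin{proof}
Take finitely many smooth functions $\chi_a$ with sum $1$ near the annulus, each supported in a ball of radius $c/4$ centred in the annulus. For each $a$ there is $q_a\in S$ such that $c\beta/4\le|\xi\cdot q_a|\le3/8$ on the support of $\chi_a$. Let $b_a$ be any real numbers. On the support of $\chi_a$, the function $e^{-2\pi i\xi\cdot q_a}-b_a$ has imaginary part of modulus $\gtrsim c\beta$, and its derivatives of each positive order are $O(\beta)$. So the multipliers
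$$M_a(\xi)=\frac{\beta\chi_a(\xi)}{e^{-2\pi i\xi\cdot q_a}-b_a}$$
have derivatives of each order bounded in terms of $c$. Since $\beta\widehat F=\sum_aM_a\,(\tau_{q_a}F-b_aF)^{\wedge}$, we obtain $\beta\|F\|\lesssim_c\max_a\|\tau_{q_a}F-b_aF\|$.
\end{proof}

\subsection{The main estimate}
Fix a real Schwartz function $\chi$ on $\K$ such that $\widehat\chi=1$ on $B(0,1)$ and $\widehat\chi=0$ outside $B(0,2)$. Put $\psi(v)=\chi(v)-2^{-k}\chi(v/2)$. Then $\psi\in\cV$, and
\begin{equation}\label{eq:psi}
\|\tau_q\psi\|\lesssim(1+|q|)^{-10},\qquad\|\tau_{q+q'}\psi-\tau_q\psi\|\lesssim|q'|(1+|q|)^{-10}\quad(|q'|\le1).
\end{equation}

\begin{proposition}\label{prop:key}
Suppose that $\gamma>\lambda$. Then there is $c>0$ such that, for all $\pi\in\Pi$, $v\in\K$, integers $t,T\ge0$ and $Q\in\cQ_t$,
$$\Big|\int_Q\psi\big(2^{t+T}(v-\pi(z))\big)\,d\mu(z)\Big|\lesssim2^{-s(t+T)+(\gamma-c)T}.$$
\end{proposition}

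\section{A magnified fibre determines the past}\label{sec:memory}

Let $Q$ be a small box and $z\in X$. The level set of $\pi\circ G_Q$ through $z$ is a smooth curve over $\K$. We denote its $r$-jet at $z$ by $\jet(Q,z)$. Distances between jets of unparametrized curves are measured in a fixed Riemannian metric. The jets we meet stay in a compact set. For two graphs $y=\varphi(x)$ of bounded slope through $z$, the distance is therefore comparable to the Euclidean distance between the vectors $(\varphi'(x),\ldots,\varphi^{(r)}(x))$.

The next lemma is the only place where non-resonance enters the proof of Proposition \ref{prop:key}.

\begin{lemma}\label{lem:memory}
There exist $r\ge1$, $\kappa>0$ and $t_*$ such that the following holds for all $\pi\in\Pi$, $z\in X$, $j\ge0$ and $t\ge t_*+j$. Let $\mathcal S\subset\cQ_t$, and suppose that $\{\jet(Q,z):Q\in\mathcal S\}$ has diameter at most $2^{-j/\kappa}$. Let $Q^*$ denote the box of $\cQ_{t-j}$ containing $Q$. Then the map $G_{Q^*}^{-1}\circ G_Q$ takes $O((j+1)^2)$ values as $Q$ ranges over $\mathcal S$.
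\end{lemma}

\begin{proof}
We treat case (C). In case (R) there is only one word, and the conditions on slopes are omitted.

We claim that there are $r$, $c_0>0$ and $n_0$ with the following property. Suppose that the words of two boxes all have length at least $n_0$, that their $r$-jets at a point of $X$ are within $c_0$, and that the slope of the first has modulus in $[\Lambda^{-1},\Lambda]$. Then the two boxes have the same pair of last letters.

If the claim fails, take counterexamples with $r,n_0\to\infty$ and $c_0\to0$. The slope for the box $(f_a\times g_b)(X)$ has modulus $\asymp|f_a'(0)|/|g_b'(0)|$. Along a subsequence the base points converge, and the reversed words of the first box converge to a past $(\omega,\eta)$. Moreover,
$$\frac{\pi\circ G_Q-\pi\circ G_Q(0)}{|f_a'(0)|}\longrightarrow c_1h^\Phi_\omega(x)+c_2h^\Psi_\eta(y)$$
with all derivatives near $X$, where $c_1c_2\ne0$. The same holds for the second box. In the limit we get two limit curves, with different most recent letters, which have the same jets of all orders at a point of $X$. Since they are analytic, they coincide. This contradicts non-resonance and proves the claim.

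We now delete letters one at a time. If the slope has modulus at most $1$, delete the last letter $i$ of the first word, and move the base point by $f_i\times{\rm id}$. Otherwise do the same with the second word. The new level curve is the image of the old one, and its slope is divided by $f_i'$ or multiplied by the derivative of the deleted map of $\Psi$. For a box of $\cQ_t$ the modulus of the slope starts out $\asymp1$. It therefore enters $[\Lambda^{-1},\Lambda]$ after at most $n_1=O(1)$ deletions, and then stays there. In particular, the two words always have comparable contractions.

Split $\mathcal S$ into $O(1)$ families according to the last $n_1$ letters of each word. Fix $Q$ in one family, and let $\tilde Q$ belong to the same family. Carry out the deletions prescribed by $Q$ on both boxes. Each deletion of a common letter multiplies the distance between the jets by $O(1)$. By the claim, the deleted letters agree as long as this distance is below $c_0$ and the words have length at least $n_0$.

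After $O(j+1)$ deletions, the remaining words have contractions exceeding $2^{-(t-j)}$ by a large fixed factor, and we stop. If $t_*$ is large, $\kappa$ is small and $j$ is large, both conditions hold up to this moment. Hence the words defining $G_{\tilde Q^*}^{-1}\circ G_{\tilde Q}$ are suffixes, of length $O(j+1)$, of the words of $Q$. This proves the lemma for large $j$. For bounded $j$ it is trivial.
\end{proof}

\section{A random descent along a fibre}\label{sec:descent}

In this section and the next, we assume that $\gamma>\lambda$ and that Proposition \ref{prop:key} is false. There is then a sequence of data $(\pi,v,t,T,Q_0)$, with $Q_0\in\cQ_t$ and $T\to\infty$, for which the integral has modulus at least $2^{-s(t+T)+\gamma T-o(T)}$. The notation $o(\cdot)$ refers to this sequence, and $T$ is always assumed to be large.

\subsection{Parameters}
Take $r,\kappa,t_*$ from Lemma \ref{lem:memory}, and fix
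$$\lambda<\lambda_1<\lambda_2<\gamma,\qquad\eps_0=\frac{\gamma}{4s},\qquad\alpha=\frac2{2r+1}.$$
We then choose, in this order, a small $\eps>0$, a large integer $n\ge1/\eps$, a large integer $M$ and a small $\delta>0$. Implied constants do not depend on these four parameters.

By passing to a sub-box a bounded number of levels further down, and keeping $t+T$ fixed, we may assume that $t\ge t_*$ and that $T=Nn$ for an integer $N$. Put $t_i=t+in$ and $R=2^{t_N}$. The boxes of $\cQ_{t_i}$ inside $Q_0$ form level $i$ of a tree, for $0\le i\le N$. The words {\em child} and {\em descendant} refer to this tree.

\subsection{Weights}
Define a $\cV$-valued measure on $Q_0$, and its variation, by
$$\sigma(E)=R^s\int_E\tau_{R(\pi(z)-v)}\psi\,d\mu(z),\qquad|\sigma|(E)=R^s\int_E\|\tau_{R(\pi(z)-v)}\psi\|\,d\mu(z).$$
Evaluating $\sigma(Q_0)$ at $0$ and using \eqref{eq:bern}, we get
\begin{equation}\label{eq:big}
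\|\sigma(Q_0)\|\ge2^{\gamma T-o(T)}.
\end{equation}
Now cover $\K$ by balls of radius $1/R$ and apply \eqref{eq:tube}. For $Q$ at level $i$ and $A\ge0$, this gives
\begin{equation}\label{eq:tail}
R^s\int_{Q\cap\{R|\pi-v|\ge A\}}(1+R|\pi-v|)^{-10}\,d\mu\le(1+A)^{-8}\,2^{\gamma(N-i)n+o(T)}.
\end{equation}
In particular, $|\sigma|(Q_0)\le2^{\gamma T+o(T)}$.

We define weights from the leaves upwards. At level $N$, put $W(Q)=|\sigma|(Q)$. At the other levels, put
$$W(Q)=\tfrac12\big(\|\sigma(Q)\|+W_1(Q)\big).$$
Here $W_j(Q)$ denotes the sum of the weights of the descendants of $Q$ lying $j$ levels below it, and $W_0=W$. All weights are positive, and induction gives
\begin{equation}\label{eq:W}
\|\sigma(Q)\|\le W(Q)\le W_1(Q)\le2W(Q).
\end{equation}
The {\em loss} at $Q$ is $\ell(Q)=\log(W_1(Q)/W(Q))\ge0$.

The weights are designed to have the following two properties. The first says that a small loss forces the contributions of the descendants to be aligned.

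\begin{lemma}\label{lem:align}
Let $Q$ be at level $i$, let $1\le j\le N-i$, and suppose that $\ell(Q)\le\delta\le2^{-j}$. Then $\|\sigma(Q)\|\ge W(Q)/2$. Moreover, with $F=\sigma(Q)/\|\sigma(Q)\|$,
$$\sum_B\|\sigma(B)-W(B)F\|\lesssim(2^j\delta)^{1/2}\,W(Q),$$
where $B$ runs over the descendants $j$ levels below $Q$.
\end{lemma}

\begin{proof}
Put $a=\|\sigma(Q)\|$. We have $W_0-a=W_1-W_0\le\delta W_0$, which gives the first assertion. By the triangle inequality, $2W_l\ge a+W_{l+1}$. So $W_{l+1}-a\le2(W_l-a)$, and hence $W_j-a\le2^j\delta W_0$. Since $\|\sigma(B)\|\le W(B)$,
$$\|\sigma(B)-W(B)F\|^2\le2W(B)\big(W(B)-\langle\sigma(B),F\rangle\big).$$
By the Cauchy--Schwarz inequality, the sum in the statement is at most $(2W_j(W_j-a))^{1/2}$.
\end{proof}

The second property bounds the effect of a slowly varying translation in terms of $W$, which may be much smaller than $|\sigma|$.

\begin{lemma}\label{lem:lip}
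Let $B$ be at level $i$, and let $z_B\in B$. If $q:B\to\K$ is Lipschitz and $|q|\le1$, then
$$\Big\|\int_B\tau_{q(z)}\,d\sigma(z)-\tau_{q(z_B)}\sigma(B)\Big\|\lesssim{\rm Lip}(q)\,2^{-t_i}\,W(B).$$
\end{lemma}

\begin{proof}
Choose a point in each descendant of $B$, and approximate $q$ at each level by its values at these points. By \eqref{eq:bern}, passing from level $i+j-1$ to level $i+j$ changes the integral by $O({\rm Lip}(q)2^{-t_{i+j-1}}W_j(B))$. The error remaining at level $N$ is $O({\rm Lip}(q)2^{-t_N}W_{N-i}(B))$. Since $W_j(B)\le2^jW(B)$ and $n\ge2$, these errors are dominated by a geometric series.
\end{proof}

\subsection{The descent}
Let $Q_0\supset Q_1\supset\cdots\supset Q_N$ be the random path which moves from $Q$ to a child $Q'$ with probability $W(Q')/W_1(Q)$. The probability of an initial segment $Q_0,\ldots,Q_i$ is
\begin{equation}\label{eq:prob}
\frac{W(Q_i)}{W(Q_0)}\,2^{-\ell(Q_0)-\cdots-\ell(Q_{i-1})}\le W(Q_i)\,2^{-\gamma T+o(T)}.
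\end{equation}
The leaves have weight $O(1)$, and so
\begin{equation}\label{eq:entropy}
H(Q_N)\ge\gamma T-o(T).
\end{equation}

Call a child {\em popular} if it is near $v$ and its transition probability is at least $2^{-(s+1)n}$. A level $i$ is {\em good} for a path if $i\le(1-\eps)N$ and
\begin{itemize}
\item[(G1)] $\ell(Q_i)\le\delta$;
\item[(G2)] $W(Q_i)\ge2^{\gamma(N-i)n-\eps T}$;
\item[(G3)] $Q_i$ has at least $2^{\lambda_2n}$ popular children.
\end{itemize}
A path is {\em typical} if at most $\sqrt\eps N$ of its levels are not good, and
\begin{equation}\label{eq:close}
\dist(v,\pi(Q_N))\le2^{\eps T}/R.
\end{equation}

\begin{lemma}\label{lem:typical}
The path is typical with probability $1-O(\sqrt\eps)$.
\end{lemma}

\begin{proof}
By \eqref{eq:prob} and \eqref{eq:tail}, the bound \eqref{eq:close} fails with probability $o(1)$. When it holds, $Q_i$ is near $v$ for every $i\le(1-\eps)N$. By Markov's inequality, it remains to show that the expected number of levels which are not good is $O(\eps N)$.

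From \eqref{eq:prob} we get $\E\,2^{\sum_{i<N}\ell(Q_i)}=|\sigma|(Q_0)/W(Q_0)\le2^{o(T)}$. By Jensen's inequality, $\E\sum_{i<N}\ell(Q_i)=o(T)$. Thus (G1) fails at $o(N)$ levels on average.

At most $2^{\gamma in+o(T)}$ boxes of level $i$ are near $v$. By \eqref{eq:prob}, the probability that $Q_i$ is near $v$ and violates (G2) is at most $2^{-\eps T+o(T)}$.

Finally, a box has $O(2^{sn})$ children. If $n$ is large, at most $2^{(\gamma+\eps)n}$ of them are near $v$. Those which are near $v$ but not popular have total transition probability $O(2^{-n})$. Separating the popular children from the others, we find for $i+1\le(1-\eps)N$ that
$$H(Q_{i+1}\mid Q_i)\le(\gamma+\eps)n-(\gamma-\lambda_2)\,n\,\Prob\big(Q_i\text{ violates (G3)}\big)+O(1).$$
For the remaining $O(\eps N)$ values of $i$, this entropy is $O(n)$. We sum over $i$, use $N\le\eps T$, and compare with \eqref{eq:entropy}. It follows that (G3) fails at $O(\eps N)$ levels on average.
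\end{proof}

\section{The future almost determines the fibre}\label{sec:few}

The {\em future} of a path at time $i$ is the box $Z_i=G_{Q_i}^{-1}(Q_N)$. This section is devoted to the following estimate.

\begin{proposition}\label{prop:few}
Let $i\le(1-\eps_0)N$, let $Z$ be a box, and let $z_0=(x_0,y_0)\in Z$. The jets $\jet(Q_i,z_0)$ of the typical paths with $Z_i=Z$ can be covered by $2^{O(\sqrt\eps T)}$ sets of diameter at most $2^{-\alpha\eps_0T/3}$.
\end{proposition}

We fix $i$, $Z$ and $z_0$, and consider only typical paths with $Z_i=Z$. Put $D=(N-i)n\ge\eps_0T$. For $l\ge i$, put $\rho_l=C_02^{-(l-i)n}$, where the constant $C_0$ is chosen so that $G_{Q_i}^{-1}(Q_l)\subset B(z_0,\rho_l)$ for every path. Let $l_0$ be the least $l$ with $(l-i)n\ge\alpha D$.

\subsection{A polynomial model}
For a given path, let
$$\Xi(z)=R\big(\pi(G_{Q_i}z)-v\big).$$
By \eqref{eq:close}, we have $|\Xi(z_0)|\lesssim2^{\eps T}$. Near $z_0$ we have $|\partial_y\Xi|\asymp2^D\gtrsim|\partial_x\Xi|$, after exchanging the coordinates if necessary in case (R). The two choices of coordinates are treated separately and in the same way. On a ball of fixed radius about $z_0$ we can thus write
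$$\Xi(z)=\Xi(z_0)+2^DU(z)\big(y-\varphi(x)\big).$$
Here $|U|\asymp1$, the function $U$ is uniformly Lipschitz, and $\varphi$ is bounded in $C^{r+1}$. The graph of $\varphi$ is the level curve through $z_0$.

Let $P$ be the Taylor polynomial of $\varphi$ of degree $r$ at $x_0$. Round $U(z_0)$ to a point $U_0$ of a grid of mesh $2^{-3\eps T}$, and put
$$p(x)=2^DU_0P(x)-\Xi(z_0).$$
Since $(r+1)\alpha-1=\alpha/2$, we have $2^D|\varphi-P|\lesssim2^{-\alpha D/2}$ on $B(x_0,\rho_{l_0})$. Suppose that $z\in B(z_0,\rho_{l_0})$ and that either $\Xi(z)$ or $2^DU_0y-p(x)$ is $O(2^{\eps T})$. Then $2^D|y-\varphi(x)|\lesssim2^{\eps T}$. If $\eps$ is small compared with $\alpha\eps_0$, it follows that
\begin{equation}\label{eq:model}
\Xi(z)=2^DU_0y-p(x)+O(2^{-2\eps T}).
\end{equation}

We divide the paths into {\em classes}. Two paths in one class are required to have
\begin{itemize}
\item the same choice of coordinates and the same $U_0$;
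\item values of $p(x_0)$ differing by at most $\frac12$;
\item the same set of good levels;
\item the same boxes $G_{Q_i}^{-1}(Q_l)$ for $i\le l\le N$.
\end{itemize}
The words of $G_{Q_i}^{-1}(Q_l)$ are prefixes of the words of $Z$, with contraction $\asymp\rho_l$. So there are $O(1)$ choices for each of these boxes. As $N\le\eps T$, we need only $2^{O(\eps T)}$ classes.

\subsection{Comparison of two paths}
The next lemma says that two curves in one class cannot begin to separate at a good level.

\begin{lemma}\label{lem:gap}
Let $p$ and $\tilde p$ be the polynomials of two paths in the same class, and let $l\ge l_0$ be good. If $[p-\tilde p]_{\rho_l}\le\frac1{40}$, then $[p-\tilde p]_{\rho_l}\le\frac1{40}2^{-rn}$.
\end{lemma}

\begin{proof}
Put $\beta=[p-\tilde p]_{\rho_l}$, and suppose that $\frac1{40}2^{-rn}<\beta\le\frac1{40}$. We mark the objects of the second path with a tilde. The map $\Theta=G_{\tilde Q_i}\circ G_{Q_i}^{-1}$ sends $Q_l$ onto $\tilde Q_l$. Define $q$ on $Q_l$ by
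$$q\big(G_{Q_i}(x,y)\big)=p(x)-\tilde p(x).$$
Then $|q|\le1$, the oscillation of $q$ is at most $4\beta$, and ${\rm Lip}(q)\lesssim2^{t_l}$.

\smallskip
{\em Step 1: the two measures differ by the translation $\tau_q$.} Put $b=\Delta_{\tilde Q_i}(z_0)/\Delta_{Q_i}(z_0)\asymp1$. We claim that
\begin{equation}\label{eq:compare}
\sigma(\Theta E)=b\int_E\tau_{q(z)}\,d\sigma(z)+e(E)\qquad(E\subset Q_l),
\end{equation}
where the vector measure $e$ has total variation $o(W(Q_l))$.

To see this, use \eqref{eq:jac} to write both sides as integrals over $G_{Q_i}^{-1}E$. On this set, $\Delta_{\tilde Q_i}/\Delta_{Q_i}=b+O(2^{-\alpha D})$. At the points where $\min\{|\Xi|,|\tilde\Xi|\}\le2^{\eps T}$, formula \eqref{eq:model} applies to both paths, and it gives
$$\tilde\Xi=\Xi+(p-\tilde p)+O(2^{-2\eps T}).$$
At these points we use \eqref{eq:psi}, together with \eqref{eq:tail} for $A=0$. At the other points we bound the two integrals separately, using \eqref{eq:tail} for $A=2^{\eps T}$. The variation of $e$ is therefore at most $2^{\gamma(N-l)n-2\eps T+o(T)}$, and the claim follows from (G2).

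\smallskip
{\em Step 2: many translates of one function are almost parallel.} Let $F$ and $\tilde F$ be the unit vectors in the directions of $\sigma(Q_l)$ and $\sigma(\tilde Q_l)$. By \eqref{eq:compare} and Lemmas \ref{lem:align} and \ref{lem:lip},
$$W(\tilde Q_l)\le2\|\sigma(\tilde Q_l)\|\lesssim W(Q_l).$$
Let $B$ run over the descendants of $Q_l$ at level $l+M$, and choose points $z_B\in B$. The set $\Theta B$ is a box whose sides have size $\asymp2^{-t_{l+M}}$. Since $n$ is large, it is a union of descendants of $\tilde Q_l$ at level $l+M+1$. Lemma \ref{lem:align}, applied to $\tilde Q_l$, gives
$$\sum_B\dist\big(\sigma(\Theta B),\R\tilde F\big)\lesssim(2^M\delta)^{1/2}W(Q_l).$$
On the other hand, \eqref{eq:compare}, Lemma \ref{lem:lip} for each $B$, and Lemma \ref{lem:align} for $Q_l$ give
$$\sum_B\big\|\sigma(\Theta B)-b\,W(B)\,\tau_{q(z_B)}F\big\|\lesssim\zeta\,W(Q_l),\qquad\zeta:=2^{-nM}+(2^M\delta)^{1/2}.$$
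Consequently,
$$\sum_BW(B)\dist\big(\tau_{q(z_B)}F,\R\tilde F\big)\lesssim\zeta\,W(Q_l).$$

By \eqref{eq:W}, the boxes $B$ inside a popular child have total weight at least $2^{-(s+1)n}W(Q_l)$. So each popular child contains a point $z'$ with $\dist(\tau_{q(z')}F,\R\tilde F)\lesssim2^{(s+1)n}\zeta$. Select one such point in each popular child. By \eqref{eq:bern}, any two selected points $z',z''$ satisfy
\begin{equation}\label{eq:parallel}
\dist\big(\tau_{q(z')-q(z'')}F,\R F\big)\lesssim2^{(s+1)n}\zeta.
\end{equation}

\smallskip
{\em Step 3: the translations are spread in all directions.} Pull the selected points back by $G_{Q_i}$. By (G3), we get at least $2^{\lambda_2n}$ points of $X\cap B(z_0,\rho_l)$, with mutual distances $\gtrsim2^{-n}\rho_l$. Popular children are near $v$, so $|\Xi|\lesssim2^D2^{-n}\rho_l$ at these points. Any two of them therefore satisfy
$$|y'-y''|\lesssim|x'-x''|+2^{-n}\rho_l.$$
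It follows that a ball of radius $2^{-n}\rho_l$ contains $O(1)$ of their first coordinates.

Since $\lambda_2>\lambda_1$ and $n$ is large, Lemma \ref{lem:poly} shows that for every unit vector $\xi$ there are selected points with $|\xi\cdot(q(z')-q(z''))|\ge c_n\beta$. By Lemma \ref{lem:trans}, the left side of \eqref{eq:parallel} is then, for some pair of selected points, at least a positive number depending only on $n$. This contradicts \eqref{eq:parallel} if $M$ is large and $\delta$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}
Fix a class. Let $\mathcal N_l$ be the least number of parts in a partition of its polynomials into sets of $[\cdot]_{\rho_l}$-diameter at most $\frac1{40}$. The derivatives of these polynomials at $x_0$ are $O(2^D)$, and $\rho_N\asymp2^{-D}$. Hence $\mathcal N_N=O(1)$.

We have $[\cdot]_{\rho_{l-1}}\le2^{rn}[\cdot]_{\rho_l}$, and polynomials modulo constants form a space of real dimension $kr$. So $\mathcal N_{l-1}\le2^{O(n)}\mathcal N_l$ for every $l$. If $l>l_0$ is good, Lemma \ref{lem:gap} improves this to $\mathcal N_{l-1}\le\mathcal N_l$. At most $\sqrt\eps N$ levels are not good, and thus $\mathcal N_{l_0}\le2^{O(\sqrt\eps T)}$.

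Within one part, the jets of the curves $\varphi$ differ by
$$O(2^{-D}\rho_{l_0}^{-r})=O(2^{rn}2^{-\alpha D/2}),$$
because $1-r\alpha=\alpha/2$. This is less than $2^{-\alpha\eps_0T/3}$ for large $T$. Summing over the $2^{O(\eps T)}$ classes completes the proof. \qed

\section{Proofs of Theorems \ref{thm:pair} and \ref{thm:plane}}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:key}}
We keep the assumptions of Section \ref{sec:descent} and derive a contradiction. Put $\kappa'=\min\{\eps_0,\kappa\alpha\eps_0/3\}$ and $j=\lfloor\kappa'N\rfloor$. Let $j\le i\le(1-\eps_0)N$. Then
$$Z_{i-j}=G_{Q_{i-j}}^{-1}\circ G_{Q_i}(Z_i).$$
Apply Proposition \ref{prop:few}, and then Lemma \ref{lem:memory} with $jn$ in place of $j$. Given $Z_i$, we see that $Z_{i-j}$ takes at most $2^{O(\sqrt\eps T)}$ values on typical paths. It takes $O(2^{sT})$ values altogether. By Lemma \ref{lem:typical},
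$$H(Z_{i-j})\le H(Z_i)+O(\sqrt\eps T).$$

We use this for $i=j,2j,\ldots,i_1$, where $i_1$ is the largest multiple of $j$ not exceeding $(1-\eps_0)N$. The number of steps is $O(1)$. Since $N-i_1\le2\eps_0N$, the box $Z_{i_1}$ takes $O(2^{2s\eps_0T})$ values. Therefore
$$H(Q_N)=H(Z_0)\le2s\eps_0T+O(\sqrt\eps T)=\tfrac12\gamma T+O(\sqrt\eps T).$$
For small $\eps$ this contradicts \eqref{eq:entropy}. \qed

\subsection{Consequences of the main estimate}

\begin{proposition}\label{prop:cons}
We have $\gamma\le\max\{\lambda,s-k\}$. If $s-k>\lambda$, then $\pi\mu$ has a H\"older continuous density $\varrho$, every fibre $X\cap\pi^{-1}(v)$ meets $O(2^{(s-k)t})$ boxes of $\cQ_t$, and
$$\varrho(v)\lesssim\mathcal H^{s-k}(X\cap\pi^{-1}(v))\lesssim1.$$
\end{proposition}

\begin{proof}
We may assume that $\gamma>\lambda$; this is automatic if $s-k>\lambda$. For a function $F$ on $\K$, write $F_a(v)=2^{ka}F(2^av)$. Let $Q\in\cQ_t$ and $\nu=\pi(\mu|_Q)$. Then
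$$\nu*\chi_{t+T}=\nu*\chi_t+\sum_{j=1}^T\nu*\psi_{t+j}.$$
The first term is $O(2^{(k-s)t})$, and Proposition \ref{prop:key} gives
\begin{equation}\label{eq:LP}
\|\nu*\psi_{t+j}\|_\infty\lesssim2^{(k-s)t}\,2^{(k-s+\gamma-c)j}.
\end{equation}

Choose a Schwartz function $\phi\ge0$ such that $\phi\ge1$ on $B(0,1)$ and $\widehat\phi$ is supported in $B(0,1)$. Since $\phi_a=\phi_a*\chi_a$, we have $\nu(B(v,2^{-a}))\lesssim2^{-ka}\|\nu*\chi_a\|_\infty$. A box of $\cQ_{t+T}$ near $v$ has measure $\asymp2^{-s(t+T)}$, and $\pi$ maps it into $B(v,O(2^{-t-T}))$. So the number of such boxes in $Q$ is
$$O\big((1+T)\,2^{\max\{s-k,\gamma-c\}T}\big).$$
By the definition of $\gamma$, we get $\gamma\le\max\{s-k,\gamma-c\}$. Hence $\gamma=s-k$.

The right side of \eqref{eq:LP} is now $2^{(k-s)t}2^{-cj}$. By the Littlewood--Paley characterization of H\"older spaces, $\nu$ has a H\"older continuous density, and this density is $O(2^{(k-s)t})$. Taking $Q=X$, we obtain $\varrho$. The boundedness of $\varrho$ gives the bound on the number of boxes meeting a fibre, and hence the upper bound on Hausdorff measure.

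For the lower bound, consider the measures $2^{ka}\mu|_{\pi^{-1}B(v,2^{-a})}$. As $a\to\infty$, their masses tend to a fixed positive multiple of $\varrho(v)$. Each of them gives mass $O(2^{-(s-k)t})$ to every box of $\cQ_t$. Boxes are open and closed in $X$, so a weak limit satisfies the same bounds. It is carried by the fibre, and the mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Apply Proposition \ref{prop:cons} in case (R), with $\Pi=\{\pi\}$ and $\lambda=0$. Note that every fibre has upper box dimension at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
By symmetry, we may assume that $\dimH K\le\dimH L$. First apply Proposition \ref{prop:cons} in case (R), taking for $\Pi$ the family of all orthogonal projections. This shows that \eqref{eq:lines} holds with
$$\lambda=\max\{0,\dimH K-1\}.$$
If $h\le0$, then $\dimH K\le1$, and so $\lambda=0$. If $h>0$, then $\dimH L>1$, and so
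$$h=(\dimH K-1)+(\dimH L-1)>\lambda.$$
In both situations the theorem follows from Proposition \ref{prop:cons} in case (C).
\end{proof}

\section{Genericity and proofs of the remaining statements}\label{sec:generic}

\subsection{Proof of Proposition \ref{prop:generic}}
Say that $(\Phi,\Psi)$ has property $(*)$ if $\Phi$ is non-resonant and no limit curve of the pair has two pasts with $\omega_1\ne\tilde\omega_1$. The pair is non-resonant exactly when both $(\Phi,\Psi)$ and $(\Psi,\Phi)$ have $(*)$. So it suffices to prove that $(*)$ is open and dense.

Consider a convergent sequence of pairs without $(*)$. Along a subsequence, the pasts, base points and tangent directions of the offending curves converge. Attractors, limit geometries and $\Lambda$ vary continuously. The limit pair therefore fails $(*)$ as well, which proves openness.

For density, fix $\Psi$. We may assume that the $f_i$ are polynomials. Choose an open disc $D_0\supset\overline\D$ on which every $f_i$ has non-zero derivative and takes values in $\D$. For two pasts with $\omega_1\ne\tilde\omega_1$, put
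$$\vartheta=h_{\tilde\omega}\circ h_\omega^{-1}.$$
We perturb $\Phi$ to $\Phi+e$, with $e\in\mathcal A^I$. A dot will denote the derivative at $\Phi$ in the direction $e$.

\smallskip
{\em Step 1: the linear map $e\mapsto\dot\vartheta$ has infinite rank.} Up to composition on the left with an affine map, $h_\omega$ equals $h_{(\omega_2,\omega_3,\ldots)}\circ f_{\omega_1}$. So $h_\omega$ extends to $D_0$ with non-zero derivative. Differentiating this relation shows that
$$\dot h_\omega-\frac{h_\omega'}{f_{\omega_1}'}\,e_{\omega_1}$$
extends holomorphically to $D_0$. Fix $z_*\in D_0\setminus\overline\D$. Take $e_{\omega_1}(z)=(z-z_*)^{-a}$, and let the other components of $e$ be zero. Then
$$\dot\vartheta\circ h_\omega=\dot h_{\tilde\omega}-\frac{h_{\tilde\omega}'}{h_\omega'}\,\dot h_\omega$$
extends meromorphically to $D_0$, with a pole of order exactly $a$ at $z_*$. For $a=1,2,\ldots$ these functions are linearly independent.

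Now let $m$ be any positive integer, and let $w\in h_\omega(K)$. By polynomial approximation and the identity theorem, there are an integer $r$ and a finite-dimensional complex space $V$ of polynomial perturbations on which the $r$-jet of $\dot\vartheta$ at $w$ has complex rank at least $m$. This condition is open, and the triples $(\omega,\tilde\omega,w)$ form a compact set. So one choice of $r$ and $V$ works for all of them. It also works at $\Phi+e$, for $e$ in a small closed ball $B\subset V$, and for all $w$ in a small closed neighbourhood of $h_\omega(K)$.

\smallskip
{\em Step 2: almost every $e\in B$ gives $(*)$.} Suppose that $(\Phi+e,\Psi)$ fails $(*)$. If $B$ is small, then for some such $(\omega,\tilde\omega,w)$, and some invertible complex affine maps $A_1$ and $A_2$, one of the following holds:
\begin{itemize}
\item[(a)] $\vartheta=A_1\circ h^\Psi_{\tilde\eta}\circ(h^\Psi_\eta)^{-1}\circ A_2$ near $w$, for some pasts $\eta,\tilde\eta$ with $A_2(w)\in h^\Psi_\eta(L)$;
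\item[(b)] $A_2(0)=w$, and all Taylor coefficients of $A_1\circ\vartheta\circ A_2$ at $0$ are real.
\end{itemize}
Keeping only the terms of order at most $r$, we get in each case an equation $\mathcal E(e,\varsigma)=0$. Here $\varsigma$ collects the pasts, the point $w$ and the affine maps.

The derivative $\partial_e\mathcal E$ is continuous, and it has real rank at least $m$. In case (b) this holds because the imaginary parts of the vectors in an $m$-dimensional complex subspace span at least $m$ real dimensions. The parameter $\varsigma$ ranges over a countable union of compact sets. By Subsection \ref{ss:boxes}, $\mathcal E$ is Lipschitz in $\varsigma$ on each of them. These sets have upper box dimension less than a number $m_0$ which does not depend on $m$, $r$ or $V$.

Take a $\rho$-net, with $O(\rho^{-m_0})$ points, in one of the compact sets. For each $\varsigma$ in the net, the rank condition shows that
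$$\{e\in B:|\mathcal E(e,\varsigma)|\le C\rho\}$$
has volume $O(\rho^m)$. Choose $m>m_0$ and let $\rho\to0$. We conclude that the set of $e\in B$ for which $(*)$ fails is Lebesgue null. This proves density. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:stable}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take the set of non-resonant pairs, which is open and dense by Proposition \ref{prop:generic}. Apply Theorem \ref{thm:pair} to $\pi(x,y)=y-ux$. The second coordinate maps the fibre over $v$ onto $(uK+v)\cap L$, and it is a similarity whose ratio does not depend on $v$. The set $\{\varrho>0\}$ is open in $\C$. Its closure is the support of $\pi(\mu_K\times\mu_L)$, which is $L-uK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The pair $(d,\nu)=(\dimH K,\mu_K)$ is the unique solution of $\nu=\sum_if_i(|f_i'|^d\nu)$ with $\nu$ a probability measure on $K$; see \cite{PU}. This equation passes to limits, so $\dimH K$ and $\mu_K$ depend continuously on $\Phi$. In particular, the set $\mathcal U$ of non-resonant pairs with $h>0$ is open, and it is dense among all pairs with $h>0$.

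Take $\pi(x,y)=y-x$. Let $\mathcal U_m$ be the set of pairs in $\mathcal U$ whose density $\varrho$ has $C^{1/m}$ norm at most $m$, where $m\ge2$. By the Arzel\`a--Ascoli theorem, $\mathcal U_m$ is closed in $\mathcal U$, and on $\mathcal U_m$ the density depends continuously on the pair in the uniform norm. By Theorem \ref{thm:pair}, the sets $\mathcal U_m$ cover $\mathcal U$. Baire's theorem shows that the union of their interiors is open and dense in $\mathcal U$.

Let $(\Phi,\Psi)$ belong to this union, and suppose that $\varrho(v)>0$. The density stays positive when $\Phi$, $\Psi$ and $v$ are slightly perturbed, so $K+v$ and $L$ intersect stably. As we saw above, these $v$ are dense in $L-K$.
\end{proof}

\end{document}
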